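\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Blow-up profiles without symmetry for the parabolic-elliptic Keller-Segel system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the final blow-up profile of an arbitrary finite-mass solution of the Keller-Segel-Patlak system
\[
u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad 0=\Delta v+u\qquad\text{in }\R^3\times(0,T).
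\]
No symmetry, monotonicity or bound on the blow-up rate is assumed. We prove that $u(t)$ tends to a measure $\mu$ as $t\to T$, and that $x_0$ is a blow-up point if and only if $\limsup_{r\to0}\mu(B_r(x_0))/r\ge\eps_0$, where $\eps_0>0$ is an absolute constant. In this averaged sense, the singularity $|x|^{-2}$ of radially decreasing solutions is the weakest one that blow-up can leave behind. As consequences, the blow-up set is the singular support of $\mu$, it carries a definite mass per unit length, and the critical $L^{3/2}$ norm tends to infinity near each of its points. The proof is based on the balance of forces across planes.

\medskip\noindent
\textbf{AMS (2020) Subject Classification}: 35B44, 35B65, 35K55, 92C17.
\end{abstract}

\section{Introduction}

This paper concerns the trace that a singularity leaves at the blow-up time in the system
\begin{equation}\label{KS}
\left\{\begin{array}{ll}
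u_t=\Delta u-\nabla\cdot(u\nabla v), & x\in\R^N,\ t\in(0,T),\\[1mm]
0=\Delta v+u, & x\in\R^N,\ t\in(0,T),\\[1mm]
u(x,0)=u_0(x), & x\in\R^N,
\end{array}\right.
\end{equation}
a model of chemotaxis and of self-gravitating particles \cite{KS,JL,Bil}. Here $v=\Gamma*u$ is the Newtonian potential of $u$, the initial data satisfy
\begin{equation}\label{data}
0\le u_0\in L^1(\R^N)\cap L^\infty(\R^N),\qquad M:=\|u_0\|_{L^1}>0,
\end{equation}
and $T$ is the maximal existence time. If $T<\infty$, the blow-up set $B(u)$ consists of the points $x_0$ such that $u$ is unbounded in every neighborhood of $(x_0,T)$.

In two dimensions every blow-up point carries a Dirac mass (see Theorem B below). For $N\ge3$ this is false. The backward self-similar solutions of \cite{HMV,BCKSV} end in the locally integrable profile $C|x|^{-2}$, and radial type I blow-up is asymptotically self-similar \cite{GMS}. For radially decreasing solutions the final profile is now known exactly.

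\begin{theoa}[Souplet-Winkler \cite{SW}, Bai-Zhou \cite{BZ}, Chabi-Souplet \cite{CS}]
Let $3\le N\le9$, let $u_0$ satisfy \eqref{data} and be radial and nonincreasing, and let $T<\infty$. Then $B(u)=\{0\}$, the limit $U(x)=\lim_{t\to T}u(x,t)$ exists for $x\ne0$, and $\lim_{x\to0}|x|^2U(x)\in(0,\infty)$.
\end{theoa}

More precisely, \cite{SW} gives the upper bound $u\le C|x|^{-2}$ for all $N\ge3$, and the matching lower bound for $U$ under a further condition on $u_0$. The existence of the limit in $[0,\infty)$ is the result of \cite{BZ}. The value $0$ was excluded for $3\le N\le 9$ in \cite{CS}.

Outside this class, stronger singularities occur in $\R^3$. There are radial solutions with profile $c|x|^{-2}|\log|x||^{1/3}$ \cite{NNZ}, collapsing shells that form a Dirac mass \cite{CGMN}, and axisymmetric solutions that blow up on circles \cite{HNS,BDPM}. Nonradial perturbations of self-similar solutions are treated in \cite{LZ,LSZ}. These works construct or perturb particular solutions. For a general solution it has not been known, as far as we are aware, whether the final profile must be singular at all. This is the question behind the lower bounds in Theorem A, and we answer it in the physical dimension.

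\begin{theo}\label{main}
There is an absolute constant $\eps_0>0$ with the following property. Let $N=3$, let $u_0$ satisfy \eqref{data}, and let $T<\infty$. Then $u(t)$ converges weakly-$*$ to a finite measure $\mu$ as $t\to T$, the set $B(u)$ is compact and nonempty, and
\begin{equation}\label{crit}
x_0\in B(u)\quad\Longleftrightarrow\quad\limsup_{r\to0}\frac{\mu(B_r(x_0))}{r}\ge\eps_0 .
\end{equation}
\end{theo}

The condition in \eqref{crit} refers to the single time $T$. Nothing is assumed about the solution at earlier times.

\begin{cor}\label{cor}
In the situation of Theorem \ref{main}, the following statements hold.
\begin{itemize}
\item[(i)] $B(u)$ is the singular support of $\mu$. Outside $B(u)$, $u(t)$ converges locally uniformly to a smooth function $U$, and
\[
\mu\ \ge\ U\,dx+\tfrac{\eps_0}{2}\,\mathcal H^1|_{B(u)} .
\]
\item[(ii)] For every $x_0\in B(u)$ and $r>0$ we have $\|u(t)\|_{L^{3/2}(B_r(x_0))}\to\infty$ as $t\to T$.
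\item[(iii)] If $\mu$ is absolutely continuous near $x_0\in B(u)$, then $\limsup_{x\to x_0}|x-x_0|^2U(x)\ge\eps_0/(4\pi)$.
\item[(iv)] If $\mu\in L^p(\R^3)$ with $1\le p<3/2$, then $\mathcal H^{3-2p}(B(u))=0$.
\end{itemize}
\end{cor}

\begin{rem}
The solutions in Theorem A satisfy $\mu(B_r(0))\sim cr$, so the power of $r$ in \eqref{crit} is optimal. They also show that (ii) fails for the weak $L^{3/2}$ norm. By \cite{NNZ,CGMN}, there is no general upper bound of the same order, and by \cite{HNS,BDPM} the blow-up set can have positive length. Statement (ii) is a full limit. For the Navier-Stokes equations, the corresponding statement on the global critical norm is due to Seregin \cite{Ser}, after Escauriaza, Seregin and \v Sver\'ak \cite{ESS}. Those proofs start from a bound on the critical norm before time $T$ and use backward uniqueness. We use neither.
\end{rem}

The proofs of Theorem A work with the scalar equation for the mean of $u$ over balls, through the maximum principle and the zero number. These tools are lost without symmetry. What survives is the weak formulation, by which the local mass changes at a rate controlled by the mass and by the energy $\iint|x-y|^{2-N}u(x)u(y)$. For $N=2$ this double integral is the square of the mass. For $N=3$ it is not controlled even by $\sup_{x,r}r^{-1}\int_{B_r(x)}u$: a filament of thickness $h$ and unit mass per length has energy of order $\log(1/h)$. So the mass near a blow-up point could conceivably be carried away in an arbitrarily short time.

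We exclude this by writing the energy as an average, over all planes, of the attraction between the two sides of the plane. When the local mass is small, most planes carry little mass. Across such a light plane the attraction is a small multiple of the entropy. The equation says that attraction minus pressure is nearly the same on all parallel planes, so the few heavy planes contribute little as well. The heavy planes move in an uncontrolled way, and we follow them with a sup-convolution.

To state the resulting estimate, put $B_k=B_k(0)$, $w_k=\Gamma*(u\one_{B_k})$, $j=\nabla u-u\nabla v$, and
\[
E_k=\int_{B_k}uw_k,\qquad S_k=\int_{B_k}uw_k^2,\qquad D_k=\int_{B_k}\frac{|j|^2}{u}.
\]
For $I=(t_1,t_2)$ with $0<t_1<t_2\le T$, put $\omega(t)=\min\{t-t_1,t_2-t\}$ and
\[
Y_k(u,I)=\int_I\big(E_k+\omega\,(S_k+D_k)\big)\,dt .
\]
This quantity is nondecreasing in $k$ and in $I$.

\begin{prop}\label{key}
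There is an absolute constant $C_1$ with the following property. Let $N=3$, $K\ge8$, $0<\eps\le e^{-K}$ and $|I|\le1$. If
\begin{equation}\label{hyp}
\sup_{t\in I}\int_{\R^3}\frac{u(y,t)}{1+|y|^2}\,dy\le\eps\qquad\text{and}\qquad Y_8(u,I)\le K\eps,
\end{equation}
then
\begin{equation}\label{concl}
\int_IE_5\,dt\le\frac{C_1K\eps}{|\log\eps|}\qquad\text{and}\qquad Y_3(u,I)\le C_1K^{7/8}\eps .
\end{equation}
\end{prop}

The interval $I$ may be arbitrarily short and may end at the blow-up time. This is what allows smallness to be propagated backward from $t=T$.

The closest earlier result without symmetry is two-dimensional.

\begin{theob}[Senba-Suzuki \cite{SS}]
Consider $u_t=\Delta u-\nabla\cdot(u\nabla v)$, $0=\Delta v-v+u$ in a smooth bounded planar domain, with Neumann boundary conditions. If $T<\infty$, then $B(u)$ is finite and $u(t)\rightharpoonup f\,dx+\sum_{x\in B(u)}m_x\delta_x$ with $0\le f\in L^1$. Moreover, $m_x\ge8\pi$ at interior points and $m_x\ge4\pi$ at boundary points.
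\end{theob}

\begin{rem}
Corollary \ref{cor}(i) is a three-dimensional counterpart of Theorem B, with length in place of the number of points and without the sharp constant. The symmetrized weak formulation \eqref{weak} is the one used in \cite{SS}. Measuring stress by pair forces across a plane goes back to Irving and Kirkwood \cite{IK}. The contact set of a sup-convolution is a standard tool for fully nonlinear equations (see \cite{CC}), and the iteration over scales follows the pattern of \cite{CKN}.
\end{rem}

Section 2 develops the estimates across planes and proves Proposition \ref{key}. Section 3 derives Theorem \ref{main} and Corollary \ref{cor} from it.

\section{Preliminaries}

From now on $N=3$ and $\Gamma(x)=1/(4\pi|x|)$. The letter $C$ denotes absolute constants. In particular, $C$ never depends on $K$ or $\eps$.

\subsection{Local existence and weak formulation}

The following facts are standard (see e.g.\ \cite{Bil}). They follow from the contraction principle in $L^1\cap L^\infty$, the bound $\|\nabla v\|_\infty\le C\|u\|_1^{1/3}\|u\|_\infty^{2/3}$, and parabolic regularity.

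\begin{prop}\label{local}
Under \eqref{data}, problem \eqref{KS} has a unique maximal mild solution. It is smooth and positive for $0<t<T$, and $\int u(t)=M$. The functions $u$, $\nabla v$ and their derivatives are bounded on $\R^3\times[t_1,t_2]$ whenever $0<t_1<t_2<T$. If $T<\infty$, then $\|u(t)\|_\infty\to\infty$ as $t\to T$.
\end{prop}

Since $|\nabla u|^2\le2u\|D^2u\|_\infty$, the function $|j|^2/u$ is also bounded on $\R^3\times[t_1,t_2]$. The equation reads $u_t=\nabla\cdot j$. For a compactly supported Lipschitz vector field $X$, the antisymmetry of $\nabla\Gamma$ gives
\begin{equation}\label{weak}
\int j\cdot X=-\int u\,\nabla\cdot X+\frac1{8\pi}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^3}\,u(x)u(y)\,dx\,dy .
\end{equation}

In the rest of this section we only consider times at which $\int u/(1+|y|^2)\le\eps\le e^{-8}$. Then, for $2\le k\le8$,
\begin{equation}\label{far}
\int_{B_8}u\le65\eps,\qquad|\nabla(v-w_8)|\le C\eps\ \text{ in }B_7,\qquad w_8\le w_k+C\eps\ \text{ in }B_{k-1}.
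\end{equation}
If $X$ vanishes outside $B_{k-1}$, we split the double integral in \eqref{weak} into $B_k\times B_k$ and its complement, and get
\begin{equation}\label{weak2}
\Big|\int j\cdot X+\int u\,\nabla\cdot X\Big|\le C\,\mathrm{Lip}(X)\,(E_k+\eps^2).
\end{equation}

\subsection{An entropy estimate}

Put
\[
\ell=\log_+(u/\eps),\qquad A=\eps+\eps^{3/4}D_8^{1/4}.
\]

\begin{lem}\label{entropy}
For $k\in\{5,8\}$,
\[
\int_{B_{k-1}}u(1+\ell)\le C(E_k+A),\qquad\int_{B_{k-1}}u(1+\ell^2)\le C(S_k+A).
\]
\end{lem}

\begin{proof}
Let $q=ue^{-w_8}/\eps$. Then $q\le u/\eps$ and $\nabla\log q=j/u+\nabla(v-w_8)$. By \eqref{far},
\[
\int_{B_7}\big(q+|\nabla\sqrt q|^2\big)\le C(1+D_8/\eps),\qquad\int_{B_7}q\le C.
\]
The Sobolev inequality gives $\|q\|_{L^3(B_7)}\le C(1+D_8/\eps)$. By H\"older's inequality,
\[
\eps\int_{B_7}q^{7/6}\le\eps\Big(\int_{B_7}q\Big)^{11/12}\Big(\int_{B_7}q^3\Big)^{1/12}\le CA .
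\]
At points where $\log q\le8w_8$ we have $\ell\le9w_8$. At all other points $q>1$ and $u/\eps=qe^{w_8}\le q^{9/8}$. Hence
\[
u\ell^p\le9^puw_8^p+C\eps q^{7/6},\qquad p=1,2 .
\]
We integrate this over $B_{k-1}$ and use the last inequality in \eqref{far}.
\end{proof}

\subsection{Attraction across planes}

For a unit vector $e$ write $x_e=x\cdot e$. For a bounded, compactly supported $f\ge0$ and $a\in\R$, define
\[
\bar f(a)=\int_{\{x_e=a\}}f\,d\mathcal H^2,\qquad
\sigma_f(a)=\frac1{4\pi}\iint_{y_e<a<x_e}\frac{x_e-y_e}{|x-y|^3}\,f(x)f(y)\,dx\,dy .
\]
Thus $\sigma_f(a)$ is the normal component of the attraction between the two sides of the plane $\{x_e=a\}$. Let $de$ be the uniform probability measure on $S^2$. Under $de$, the variable $z\cdot e$ is uniformly distributed on $[-|z|,|z|]$. Therefore
\begin{equation}\label{aver}
\int_{S^2}\!\int_\R\sigma_f\,da\,de=\frac16\int f\,(\Gamma*f),\qquad
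\int_{S^2}\!\int_\R\bar f^{\,2}\,da\,de=2\pi\int f\,(\Gamma*f).
\end{equation}
Given $e$ and $\eta>0$, we call $a$ \emph{light} for $f$ if
\[
\int_{|x_e-a|\le r}f\le4\eta r\qquad\text{for all }r>0,
\]
and \emph{heavy} otherwise. A point that is light for $f$ is light for every smaller function.

\begin{lem}\label{light}
Let $0\le f\le u\one_{B_5}$ and $\eta\ge\eps$, and let $Z$ be the set of heavy points for $f$. Then
\[
|Z|\le\frac C\eta\int f,\qquad\int_{\R\setminus Z}\sigma_f\,da\le C\eta\int f\,(1+\ell).
\]
\end{lem}

\begin{proof}
The first bound is the Hardy-Littlewood maximal inequality for $\bar f$.

Let $P$ be the set of pairs $(x,y)$ such that some light point lies between $x_e$ and $y_e$. By Fubini's theorem and the symmetry of $P$,
\[
\int_{\R\setminus Z}\sigma_f\,da\le C\iint_{(x,y)\in P,\ f(y)\le f(x)}\frac{f(x)f(y)}{|x-y|}\,dx\,dy .
\]
Fix $x\in B_5$ and a dyadic number $r\le16$. Consider the points $y$ in the domain of integration with $r/2<|x-y|\le r$. If there is such a point, then a light $a$ satisfies $|a-x_e|\le r$, and so $\int_{B_r(x)}f\le8\eta r$. The integral of $f$ over these points is also at most $Cf(x)r^3$. Hence the integral in $y$ is at most
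\[
C\sum_{r\le16\ \rm dyadic}\min\{\eta,f(x)r^2\}\le C\eta\Big(1+\log_+\frac{f(x)}\eta\Big)\le C\eta\,(1+\ell(x)).\qedhere
\]
\end{proof}

Next we bring in the equation. Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $B_5$ and supported in $B_6$. Let $\bar u$ be the marginal $\bar f$ of $f=\chi u$, and put
\[
\Phi(a,t)=\int\chi\,(x_e-a)_+\,u\,dx,\qquad
\sigma(a,t)=\frac1{4\pi}\iint_{\substack{x,y\in B_8\\ y_e<a<x_e}}\frac{\chi(x)+\chi(y)}2\,\frac{x_e-y_e}{|x-y|^3}\,u(x)u(y)\,dx\,dy .
\]
Then $\Phi_{aa}=\bar u\ge0$ and $-37\eps\le\Phi_a\le0$. Both $\sigma$ and $\bar u$ vanish for $|a|\ge8$, and
\begin{equation}\label{mono}
\sigma_f\le\sigma\qquad\text{whenever }0\le f\le u\one_{B_5}.
\end{equation}

\begin{lem}\label{balance}
For every $e\in S^2$,
\begin{align}
\sigma&\le\bar u+C\big(\eps+E_8+\sqrt{\eps D_8}\big)&&\text{for }a\in\R,\label{static}\\
|\Phi_t-\bar u+\sigma|&\le C(\eps+E_8)&&\text{for }|a|\le9.\label{dynamic}
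\end{align}
\end{lem}

\begin{proof}
Take $X=\chi(x)g(x_e)\,e$ in \eqref{weak}, with $g$ Lipschitz and $0\le g\le1$. The pairs outside $B_8\times B_8$ contribute $O(\eps^2)$. For the other pairs we write
\[
\chi(x)g(x_e)-\chi(y)g(y_e)=\tfrac{\chi(x)+\chi(y)}2\big(g(x_e)-g(y_e)\big)+\tfrac{g(x_e)+g(y_e)}2\big(\chi(x)-\chi(y)\big).
\]
The first term contributes $\int g'\sigma\,da$, and the second contributes $O(E_8)$. Moreover, $\int u\,\nabla\cdot X=\int g'\bar u\,da+O(\eps)$. The error terms do not involve $g'$, and $\sigma$ and $\bar u$ are continuous in $a$. Letting $g$ tend to $\one_{(a,\infty)}$, we find
\begin{equation}\label{force}
\int_{x_e>a}\chi\,j\cdot e=\sigma(a)-\bar u(a)+O(\eps+E_8).
\end{equation}
Since $\int_{B_6}|j|\le C\sqrt{\eps D_8}$, this proves \eqref{static}. Finally,
\[
\Phi_t=-\int_{x_e>a}\chi\,j\cdot e-\int j\cdot(x_e-a)_+\nabla\chi .
\]
For $|a|\le9$ the last integral is $O(\eps+E_8)$ by \eqref{weak2}. Together with \eqref{force}, this gives \eqref{dynamic}.
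\end{proof}

\subsection{Proof of Proposition \ref{key}}

We may assume that $t_2<T$. Indeed, \eqref{hyp} passes to subintervals, and \eqref{concl} passes to the limit by monotone convergence. H\"older's inequality and Lemma \ref{entropy} give
\begin{equation}\label{A}
\int_IA\,dt\le\eps+\eps^{3/4}\Big(\int_I\omega D_8\Big)^{1/4}\Big(\int_I\omega^{-1/3}\Big)^{3/4}\le CK^{1/4}\eps,\qquad
\int_I\int_{B_7}u(1+\ell)\le CK\eps .
\end{equation}
Throughout the proof, $f=u\one_{B_5}$.

\medskip\noindent
{\bf Step 1.} $\int_IE_5\,dt\le CK\eps/|\log\eps|$.

Fix $e$, let $\eta=\sqrt\eps$, and define
\[
\Psi(b,t)=\max_{a\in\R}\Big\{\Phi(a,t)-\frac\eta2(a-b)^2\Big\},\qquad V(t)=\int_{-8}^8(\Psi-\Phi)(b,t)\,db .
\]
Since $|\Phi_a|\le37\eps$, we have $0\le V\le C\eps^{3/2}$. For fixed $t$, let $a(b)$ be the smallest maximizer. It has the following three properties.

First, $b=a(b)-\Phi_a(a(b))/\eta$. Hence $b-37\sqrt\eps\le a(b)\le b$. Note that $37\sqrt\eps\le1$.

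Second, let $b<b'$. Adding the maximality inequalities at $b$ and $b'$ gives $a(b)\le a(b')$. The previous identity and the convexity of $\Phi$ then give $a(b')-a(b)\ge b'-b$.

Third, $a=a(b)$ is light for $\chi u$, and hence for $f$. Indeed, maximality gives
\[
\int(h-|x_e-a|)_+\,\chi u=\Phi(a+h)+\Phi(a-h)-2\Phi(a)\le\eta h^2,
\]
and we may take $h=2r$.

Consequently, the image of Lebesgue measure on $[-8,8]$ under $b\mapsto a(b)$ has a density $n$ with $0\le n\le1$ and $\int n=16$. This density vanishes outside $[-8-37\sqrt\eps,8]$ and on the set $Z$ of heavy points for $f$. Put $\theta=\one_{[-8,8]}-n$. Then
\begin{equation}\label{theta}
0\le\theta\le1\ \text{ on }[-8,8],\qquad\theta=1\ \text{ on }Z\cap[-8,8],\qquad\int|\theta|\,da\le74\sqrt\eps .
\end{equation}

The function $\Psi$ is Lipschitz in $t$. Wherever $\Psi_t(b,t)$ exists, it equals $\Phi_t(a(b),t)$, because $\Psi(b,\cdot)-\Phi(a(b),\cdot)$ has a minimum at $t$. Thus $V'=-\int\Phi_t\,\theta\,da$ for almost every $t$. By \eqref{dynamic} and \eqref{theta},
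\[
\int\sigma\theta\,da\le V'+\int\bar u\,\theta\,da+C\sqrt\eps\,(\eps+E_8).
\]
We split according to whether $u\le\eps^{3/4}$ or $\ell\ge\frac14|\log\eps|$, and obtain
\[
\int\bar u\,\theta\,da=\int\chi u\,\theta(x_e)\,dx\le C\eps^{5/4}+\frac4{|\log\eps|}\int_{B_6}u\ell .
\]
By \eqref{mono} and \eqref{theta}, $\int_Z\sigma_f\le\int\sigma\theta$. The light points are covered by Lemma \ref{light}. Altogether,
\[
\int_\R\sigma_f\,da\le V'+\frac C{|\log\eps|}\Big(\eps+E_8+\int_{B_7}u(1+\ell)\Big).
\]
We integrate over $I$, using \eqref{hyp}, \eqref{A} and $0\le V\le C\eps^{3/2}$. Then we average over $e$, using \eqref{aver}. This proves the first estimate in \eqref{concl}. In particular $\int_IE_5\,dt\le C\eps$, since $|\log\eps|\ge K$.

\medskip\noindent
{\bf Step 2.} $\int_I\omega S_5\,dt\le CK^{3/4}\eps$.

Now let $\eta=K^{-1/4}\ge\eps$ and fix $t$. For $W>0$ put $f_W=f\one_{\{w_5>W\}}$. The potential $\Gamma*(f-f_W)$ is continuous and vanishes at infinity. It is harmonic off the compact set $\overline{B_5}\cap\{w_5\le W\}$, and it is at most $W$ on that set. By the maximum principle it is at most $W$ everywhere. Hence $\Gamma*f_W\ge w_5-W$, and \eqref{aver} gives
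\begin{equation}\label{layer}
S_5=2\int_0^\infty\!\!\int f\,(w_5-W)_+\,dx\,dW\le12\int_{S^2}\!\int_0^\infty\!\!\int_\R\sigma_{f_W}\,da\,dW\,de .
\end{equation}

For fixed $e$, let $Z_W$ be the set of heavy points for $f_W$. These sets decrease as $W$ increases, and $|Z_W|\le C\eta^{-1}\int f_W$. So the function $W^*=\int_0^\infty\one_{Z_W}\,dW$ satisfies
\[
\int W^*\,da\le\frac C\eta E_5,\qquad\int(W^*)^2\,da\le\int_0^\infty2W|Z_W|\,dW\le\frac C\eta S_5 .
\]
On $Z_W$ we estimate $\sigma_{f_W}$ by \eqref{mono} and \eqref{static}. Off $Z_W$ we use Lemma \ref{light}. This gives
\[
\int_0^\infty\!\!\int_\R\sigma_{f_W}\,da\,dW\le C\eta\int fw_5(1+\ell)+\int\bar u\,W^*\,da+\frac C\eta E_5\big(\eps+E_8+\sqrt{\eps D_8}\big).
\]
The first term on the right is at most $C\eta(S_8+A)$, by Lemma \ref{entropy}. The average over $e$ of the second term is at most $C(E_8S_5/\eta)^{1/2}$, by the Cauchy-Schwarz inequality and the second identity in \eqref{aver}. We insert these bounds in \eqref{layer}, absorb $S_5$, and use $E_8\le C\sqrt{\eps S_8}$:
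\[
S_5\le C\eta\,(S_8+A)+\frac C\eta\Big(\sqrt{\eps S_8}+\eps\,(S_8+D_8)\Big).
\]
Multiply by $\omega$ and integrate over $I$. By \eqref{hyp} and \eqref{A},
\[
\int_I\omega S_5\,dt\le C\eta K\eps+\frac C\eta\big(K^{1/2}\eps+K\eps^2\big)\le CK^{3/4}\eps .
\]

\medskip\noindent
{\bf Step 3.} $\int_I\omega D_3\,dt\le CK^{7/8}\eps$.

Let $\phi$ be smooth with $0\le\phi\le1$, equal to $1$ on $B_3$ and supported in $B_4$. Put $\tilde w=\Gamma*(\phi u)$, and consider the localized free energy
\[
F=\int\phi^2u\log\frac u\eps-\frac12\int\phi u\,\tilde w .
\]
Since $u\log(u/\eps)\ge-\eps$, Lemma \ref{entropy} gives $|F|\le C(E_5+A)$. From $u_t=\nabla\cdot j$ we get
\[
F'+\int\phi^2\frac{|j|^2}u=-\int j\cdot\Big[2\phi\nabla\phi\,\Big(1+\log\frac u\eps\Big)-\tilde w\,\nabla\phi+\phi\,(\phi\nabla v-\nabla\tilde w)\Big].
\]
For $x\in B_4$ we have $\tilde w\le w_5$ and
\[
|\phi\nabla v-\nabla\tilde w|(x)\le C\int\frac{|\phi(x)-\phi(y)|}{|x-y|^2}\,u(y)\,dy\le C\,(w_5(x)+\eps).
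\]
Also $u\log^2(u/\eps)\le u\ell^2+C\eps$. By the Cauchy-Schwarz inequality and Lemma \ref{entropy},
\[
F'+D_3\le CD_8^{1/2}(S_5+A)^{1/2}.
\]
We multiply by $\omega$ and integrate by parts in $t$. Since $|\omega'|\le1$, Steps 1 and 2 and \eqref{A} yield
\[
\int_I\omega D_3\,dt\le\int_I|F|\,dt+C(K\eps)^{1/2}(K^{3/4}\eps)^{1/2}\le CK^{7/8}\eps .
\]
The three steps together prove the second estimate in \eqref{concl}.\qed

\section{The final profile}

In this section $T<\infty$. The rescaled function $u^{x,\rho}(y,s)=\rho^2u(x+\rho y,\rho^2s)$ is again a solution of \eqref{KS}. The first quantity in \eqref{hyp}, computed for $u^{x,\rho}$ at time $t/\rho^2$, is
\[
m(x,\rho,t)=\int\frac{\rho\,u(y,t)}{\rho^2+|y-x|^2}\,dy .
\]
We call a triple $(x,\rho,I)$ with $|I|\le\rho^2$ \emph{$\delta$-small} if
\[
\sup_{t\in I}m(x,\rho,t)\le\delta\qquad\text{and}\qquad Y_8(u^{x,\rho},\rho^{-2}I)\le K\delta .
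\]

Four absolute constants $s_*,\lambda,K,\eps$ are chosen, in this order. The number $s_*\in(0,1]$ is fixed in the proof of Lemma \ref{back}, and $\lambda\in(0,1/8]$ in the proof of Lemma \ref{decay}. Neither depends on $K$ or $\eps$. We then take $K\ge8$ so large that
\begin{equation}\label{K}
C_1K^{7/8}\le\lambda^6K,\qquad C_2\,(C_1K^{7/8}+1)\le K/2,
\end{equation}
where $C_2$ is the covering constant in \eqref{cover} below. Finally, $\eps\le e^{-K}$ is taken small enough for Lemmas \ref{back} and \ref{decay}.

We record two consequences of Proposition \ref{key}. Suppose that $(0,1,I)$ is $\delta$-small, with $\delta\le\eps$. Under rescaling by $\kappa\le1$, the three integrals in $Y$ are multiplied by $\kappa^{-3}$, $\kappa^{-5}$ and $\kappa^{-3}$. Hence, for $\lambda\le\kappa\le1/8$, $|x|\le1$ and $I'\subset I$,
\begin{equation}\label{Ystep}
Y_8(u^{x,\kappa},\kappa^{-2}I')\le\kappa^{-5}\,Y_3(u,I)\le\lambda K\delta .
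\end{equation}
Next, let $\psi$ be smooth and vanish for $|y|\ge3$. By \eqref{weak2} with $k=5$, for $t'<t''$ in $I$,
\begin{equation}\label{heat}
\Big|\int u\psi\,dy\,\Big|_{t'}^{t''}-\int_{t'}^{t''}\!\!\int u\,(\psi_t+\Delta\psi)\,dy\,dt\Big|\le C\|D^2\psi\|_\infty\,\frac{K\delta}{|\log\delta|}.
\end{equation}

Below, $\zeta$ is a fixed smooth function with $0\le\zeta\le1$, equal to $1$ on $B_2$ and supported in $B_3$. We also write $\varphi_\kappa(y)=\kappa/(\kappa^2+|y|^2)$.

\subsection{Existence of the final profile}

\begin{lem}\label{start}
Let $\rho_0=\max\{M/\eps,\sqrt{T/s_*}\}$. Then $(x,\rho_0,(T/2,T))$ is $\eps$-small for every $x\in\R^3$. Moreover, $u(t)$ converges weakly-$*$ to a finite measure $\mu$ as $t\to T$.
\end{lem}

\begin{proof}
After rescaling we may assume that $\rho_0=1$. Then $m(x,1,t)\le M\le\eps$ for all $x$ and $t$. For $T/2<\tau<T$ put
\[
Y_k^*(\tau)=\sup_{x\in\R^3}Y_k\big(u^{x,1},(T/2,\tau)\big).
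\]
By Proposition \ref{local}, $Y_8^*$ is finite and continuous, and it tends to $0$ as $\tau\to T/2$. Cover $B_8$ by finitely many unit balls $B_1(z)$. On each of them $w_8\le\Gamma*(u\one_{B_3(z)})+\eps$. Therefore
\begin{equation}\label{cover}
Y_8^*(\tau)\le C_2\,\big(Y_3^*(\tau)+\eps\big)
\end{equation}
with an absolute constant $C_2$. By Proposition \ref{key} and \eqref{K}, the bound $Y_8^*(\tau)\le K\eps$ implies $Y_8^*(\tau)\le K\eps/2$. By continuity, $Y_8^*(\tau)\le K\eps/2$ for all $\tau<T$. The first assertion follows by letting $\tau\to T$.

In particular, $E_8$ is integrable on $(T/2,T)$ for every choice of the center. By \eqref{weak2} and a partition of unity, $\frac d{dt}\int u\psi$ is integrable on $(T/2,T)$ for each $\psi\in C_c^\infty(\R^3)$. So $\int u(t)\psi$ has a limit. Since the mass is bounded, the limit exists for every continuous $\psi$ that vanishes at infinity.
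\end{proof}

We define $m(x,\rho,T)=\int\varphi_\rho(y-x)\,d\mu(y)$. By Lemma \ref{start}, this is the limit of $m(x,\rho,t)$ as $t\to T$.

\subsection{From the final profile back to earlier times}

The next lemma passes to a smaller scale using only the final profile. As long as the time interval is short compared with the new scale, it is not shortened.

\begin{lem}\label{back}
Let $(x_0,\rho,(T-s,T))$ be $\eps$-small, with $s\le s_*\rho^2$, and let $m(x_0,\rho/8,T)\le\eps/4$. Then $(x_0,\rho/8,(T-s',T))$ is $\eps$-small, where $s'=\min\{s,s_*(\rho/8)^2\}$.
\end{lem}

\begin{proof}
We may assume that $x_0=0$ and $\rho=1$. The bound on $Y_8$ follows from \eqref{Ystep}. Let $\psi=\zeta\varphi_{1/8}$. Then $0\le\varphi_{1/8}-\psi\le\frac14\varphi_1$. We apply \eqref{heat} on $(t,t'')$ and let $t''\to T$. For $T-s<t<T$ this gives
\[
m(0,\tfrac18,t)\le\frac\eps4+\int u(t)\psi\le\frac\eps4+\int\psi\,d\mu+Cs_*\eps+\frac{CK\eps}{|\log\eps|}.
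\]
Here $\int\psi\,d\mu\le\eps/4$. We fix $s_*$ so that $Cs_*\le1/4$, and we require $CK/|\log\eps|\le1/4$. Then the right-hand side is at most $\eps$.
\end{proof}

Once the time interval has parabolic length, diffusion makes the mass decay.

\begin{lem}\label{decay}
Let $(x_0,\rho,(t_2-s_*\rho^2,t_2))$ be $\delta$-small, with $\delta\le\eps$. Let $|x-x_0|\le\rho$ and $t_2-s_*\rho^2/4\le t_0\le t_2$. Then $(x,\lambda\rho,(t_0-s_*\lambda^2\rho^2,t_0))$ is $\lambda^{3/4}\delta$-small.
\end{lem}

\begin{proof}
Again let $x_0=0$ and $\rho=1$. The bound on $Y_8$ follows from \eqref{Ystep}. Fix $t''\in(t_0-s_*\lambda^2,t_0)$ and put $t'=t''-s_*/2$, so that $t'>t_2-s_*$. For $t'\le t\le t''$ let
\[
\psi(y,t)=\zeta(y)\,\big(e^{(t''-t)\Delta}\varphi_\lambda\big)(y-x).
\]
Since $\varphi_\lambda\le\lambda|y|^{-2}$, we have $\psi(\cdot,t')\le C\lambda/s_*$. For $|y|\ge1$ and $0\le s\le1$, both $e^{s\Delta}\varphi_\lambda$ and its gradient are bounded by $C\lambda$. As $|y-x|\ge1$ on the support of $\nabla\zeta$, it follows that $|\psi_t+\Delta\psi|\le C\lambda$. Moreover,
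\[
\|D^2\psi\|_\infty\le C\lambda^{-3},\qquad(1-\zeta(y))\,\varphi_\lambda(y-x)\le C\lambda\varphi_1(y).
\]
So \eqref{heat} gives
\[
m(x,\lambda,t'')\le\frac{C\lambda}{s_*}\,\delta+\frac{CK}{\lambda^3|\log\delta|}\,\delta .
\]
We fix $\lambda$ so that $C\lambda/s_*\le\frac12\lambda^{3/4}$, and we require $CK\lambda^{-3}/|\log\eps|\le\frac12\lambda^{3/4}$.
\end{proof}

\begin{lem}\label{reg}
If $(x_0,\rho,(T-s_*\rho^2,T))$ is $\eps$-small, then $u\le C\rho^{-2}$ in $B_{\rho/2}(x_0)\times(T-s_*\rho^2/8,T)$.
\end{lem}

\begin{proof}
Let $x_0=0$ and $\rho=1$, and put $Q=B_1\times(T-s_*/4,T)$. For $(x,t)\in Q$, repeated application of Lemma \ref{decay} with $t_0=t$ gives $m(x,\lambda^n,t)\le\lambda^{3n/4}\eps$ for all $n\ge1$. Hence
\[
N_r(x,t):=\int_{B_r(x)}u(y,t)\,dy\le Cr^{7/4}\qquad\text{for }(x,t)\in Q,\ 0<r\le1 .
\]
We also have $\int_{B_1}N_r\,dx\le Cr^3$. Thus $\|r^{-2}N_r(\cdot,t)\|_{L^4(B_1)}^4\le Cr^{-8+21/4+3}=Cr^{1/4}$. In $Q$,
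\[
|\nabla v|\le C+C\sum_{r\le1\ \rm dyadic}r^{-2}N_r ,
\]
and therefore $\|\nabla v(t)\|_{L^4(B_1)}\le C$.

Let $\xi$ be smooth with $0\le\xi\le1$. We take it equal to $0$ near the parabolic boundary of $Q$, and equal to $1$ on $B_{1/2}\times(T-s_*/8,T)$. The function $g=\xi^{56}u$ satisfies
\[
g_t-\Delta g=F_0+\nabla\cdot F_1,\qquad|F_0|+|F_1|\le C(1+|\nabla v|)\,\xi^{54}u .
\]
For $\tau<T$ let $G$ be the supremum of $g$ up to time $\tau$, which is finite. Since $(\xi^{54}u)^{28}=g^{27}u$, H\"older's inequality gives $\|F_i(t)\|_{L^{7/2}}\le CG^{27/28}$ for $t\le\tau$. The norm of $\nabla e^{s\Delta}$ from $L^{7/2}$ to $L^\infty$ is at most $Cs^{-13/14}$, and that of $e^{s\Delta}$ is at most $Cs^{-3/7}$. Both are integrable near $s=0$. Duhamel's formula gives $G\le CG^{27/28}$. Hence $G\le C$, uniformly in $\tau$.
\end{proof}

\subsection{The singularities of the final profile}

\begin{proof}[Proof of Theorem \ref{main}]
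Put $\eps_0=\eps/8$. The measure $\mu$ was obtained in Lemma \ref{start}. If $x_0\notin B(u)$, then $\mu$ has a bounded density near $x_0$, and the upper limit in \eqref{crit} is zero. It remains to prove the converse and the assertion on $B(u)$.

\medskip\noindent
{\bf Step 1.} If the upper limit in \eqref{crit} is less than $\eps_0$, then $x_0\notin B(u)$.

Choose $r_1$ such that $\mu(B_r(x_0))\le\eps_0r$ for $r\le r_1$. Then
\[
m(x_0,\rho,T)=\int_0^\infty\frac{2\rho r}{(\rho^2+r^2)^2}\,\mu(B_r(x_0))\,dr\le\frac\pi2\eps_0+\frac{\rho M}{r_1^2}.
\]
So there is $\rho_1\le\rho_0$ such that $m(x_0,\rho,T)\le\eps/4$ for all $\rho\le\rho_1$.

Consider the functions $E_8$ and $(T-t)(S_8+D_8)$ with center $x_0$. By Lemma \ref{start}, they are integrable near $T$ at scale $\rho_0$, and hence also at the smaller scale $\rho_1$. Their integrals over $(T-s,T)$ therefore tend to $0$ with $s$. In addition, $m(x_0,\rho_1,t)\to m(x_0,\rho_1,T)\le\eps/4$. Thus $(x_0,\rho_1,(T-s,T))$ is $\eps$-small for some $s\in(0,s_*\rho_1^2]$.

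We apply Lemma \ref{back} at the scales $8^{-n}\rho_1$. After finitely many steps we reach a scale $\rho$ with $s_*\rho^2\le s$. At that scale $(x_0,\rho,(T-s_*\rho^2,T))$ is $\eps$-small, and Lemma \ref{reg} shows that $x_0\notin B(u)$.

\medskip\noindent
{\bf Step 2.} $B(u)$ is compact and nonempty.

Let $n$ be the least integer such that $\rho=8^{-n}\rho_0$ satisfies $s_*\rho^2\le T/2$. Since $\mu$ is finite, there is $R$ such that $m(x,8^{-k}\rho_0,T)\le\eps/4$ for $|x|\ge R$ and $1\le k\le n$. For these $x$, Lemmas \ref{start} and \ref{back} show that $(x,\rho,(T-s_*\rho^2,T))$ is $\eps$-small. By Lemma \ref{reg}, $u$ is bounded in $\{|x|\ge R\}\times(T/2,T)$. So the closed set $B(u)$ is bounded. If it were empty, $u$ would be bounded on $\R^3\times(T/2,T)$, contrary to Proposition \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Near a point outside $B(u)$, the function $u$ is bounded up to time $T$. There $v$ is the sum of the potential of a bounded density and a bounded harmonic function. Interior elliptic and parabolic estimates then bound $u_t$ and all spatial derivatives of $u$. This gives the convergence to a smooth limit $U$. By \eqref{crit}, $\mu$ has no bounded density near any point of $B(u)$. So $B(u)$ is the singular support of $\mu$.

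For a finite measure $\mu$, the inequality $\limsup_{r\to0}\mu(B_r(x))/(2r)\ge c$ on a Borel set $H$ implies $\mu(H)\ge c\,\mathcal H^1(H)$ \cite[Theorem 2.56]{AFP}. We apply this to the Borel subsets of $B(u)$ with $c=\eps_0/2$.

(ii) Suppose that the norm is bounded along a sequence $t_n\to T$. Then $\mu$ has a density in $L^{3/2}(B_r(x_0))$. H\"older's inequality gives $\mu(B_s(x_0))=o(s)$ as $s\to0$, contrary to \eqref{crit}.

(iii) By (i), $B(u)$ is a Lebesgue null set, so $\mu=U\,dx$ near $x_0$. If $U\le c|x-x_0|^{-2}$ near $x_0$, then $\mu(B_r(x_0))\le4\pi cr$ for small $r$. Hence $4\pi c\ge\eps_0$.

(iv) By \eqref{crit} and H\"older's inequality, $\limsup_{r\to0}r^{2p-3}\int_{B_r(x)}U^p>0$ at every $x\in B(u)$. For an integrable function $U^p$, the set of such points has zero $\mathcal H^{3-2p}$ measure \cite[Section 2.4.3]{EG}.
\end{proof}

\begin{rem}
The argument is three-dimensional. The essential point is Lemma \ref{light}: a bound $\eta r$ for the mass of slabs of width $r$ gives the scale-invariant bound $\eta r^{N-2}$ for balls only when $N=3$. We expect \eqref{crit} to hold for $N\ge4$, with $r^{N-2}$ in place of $r$, but we have not proved this. We also do not know whether the upper limit in \eqref{crit} can be replaced by a lower limit, or whether $\eps_0/2$ in Corollary \ref{cor}(i) can be replaced by $8\pi$.
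\end{rem}

\end{document}
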